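\documentclass[10pt,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Sp{\operatorname{Sp}}
\def\Ker{\operatorname{Ker}}
\def\wt{\operatorname{wt}}
\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\M{\mathcal{M}}
\def\I{\mathcal{I}}
\def\K{\mathcal{K}}
\def\G{\mathcal{G}}
\def\T{\mathcal{T}}
\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\begin{document}
\title{The finite presentability of the kernel of the Prym representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Let $p_2:\Sigma_{2g-1,2r}\to\Sigma_{g,r}$ be an unbranched double cover of a compact oriented surface, where $r=0,1$. Its symmetric mapping class group acts on the lattice of the Prym variety. We prove that the kernel of this action is finitely presented for $g\ge18$. This answers, in large genus, the Prym counterpart of Birman's question on the Torelli group. The proof uses a complex of separating curves, which we show to be simply connected, and the bounded generation of the symplectic group.
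\end{abstract}
\tableofcontents

\section{Introduction}
We write $\Sigma_{g,r}$ for a compact connected oriented surface of genus $g$ with $r$ boundary components, and $\M_{g,r}$ for its mapping class group relative to the boundary. We assume $r=0$ or $1$, and omit $r$ when it is $0$. The Torelli group $\I_{g,r}$ is the kernel of the action of $\M_{g,r}$ on $H_1(\Sigma_{g,r};\Z)$. Many finite index subgroups of $\M_{g,r}$ are extensions of an arithmetic group by $\I_{g,r}$, and their homology is studied through this extension. The following finiteness properties of the kernel are known \cite{johnson83,gaifullin1,gaifullin2}.

\begin{theorem}[Johnson, Gaifullin]
For $g\ge3$, the group $\I_{g,r}$ is finitely generated. The group $H_k(\I_{g,r};\Z)$ is finitely generated for $k\le g-2$, and also for $(g,k)=(3,2)$.
\end{theorem}

Birman \cite[Problem 29]{birman} asked whether $\I_g$ is finitely presented. The question is recorded as open in \cite{gaifullin2}. Kassabov--Putman \cite{kp} and Minahan--Putman \cite{mp} obtained earlier results on $H_2$, and Ershov \cite{ershov} proved that certain partial Torelli subgroups of the automorphism group of a free group are finitely presented.

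An unbranched double cover $p_2:\Sigma_{2g-1,2r}\to\Sigma_{g,r}$ gives a second symplectic representation. The symmetric mapping class group $\hat\M_{(g,r)}(p_2)$ of Birman--Hilden \cite{bh} acts on the anti-invariant homology of the cover, which is the lattice of the Prym variety. This defines the Prym representation
\[
\tilde\iota:\hat\M_{(g,r)}(p_2)\to\Sp(2g-2;\Z).
\]
Looijenga \cite{looijenga} studied the images of such representations. Sato \cite{sato} compared the theta multipliers of $\tilde\iota$ and of the ordinary symplectic representation, and deduced $H_1(\hat\M_{(g,r)}(p_2);\Z)\cong\Z/4\Z$ for $g\ge4$. Zhong \cite{zhong1} has since studied abelianizations for other cyclic covers.

We study the \emph{Prym kernel} $\K_{g,r}:=\Ker\tilde\iota$. The group $\K_g$ is the orbifold fundamental group of the moduli space of double covers together with a symplectic basis of the Prym lattice. Thus it is to the Prym map what $\I_g$ is to the period map. Our main result is the following.

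\begin{theorem}\label{main}
For $r=0,1$ and $g\ge18$, the Prym kernel $\K_{g,r}$ is finitely presented.
\end{theorem}

The usual presentation of a group extension then gives a uniform statement for all subgroups containing $\K_{g,r}$, including the finite index subgroups defined by level structures on the Prym variety.

\begin{corollary}
Let $g\ge18$. Then $H_2(\K_{g,r};\Z)$ is finitely generated. Moreover there is a constant $C=C(g)$ with the following property. If a subgroup $\Lambda\subset\Sp(2g-2;\Z)$ has a presentation with $n$ generators and relations in total, then $\tilde\iota^{-1}(\Lambda)$ has one with at most $C(n+1)$.
\end{corollary}

The geometric input concerns a primitive class $y$ in the Prym lattice. Let $X_y$ be the complex of separating curves on $\Sigma_g$ which have a closed lift representing $y$.

\begin{theorem}\label{thm:X}
For $g\ge18$, the complex $X_y$ is connected and simply connected.
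\end{theorem}

We do not expect the bound $18$ to be optimal. The proof is special to double covers, and we make no claim about other covers or about $\I_g$ itself.

Several ideas come from earlier work. Gaifullin \cite{gaifullin1} controls the action of a transvection on $H_*(\I_g;\Z)$ by the complex of homologous curves, and then applies Tavgen's bounded generation theorem. Lemma \ref{lem:limit} is a nonabelian version of his first step. The poset in Section \ref{sec:X} is an equivariant version of the complex of minimizing cycles of Bestvina--Bux--Margalit \cite{bbm}, in the enlarged form of Hatcher \cite{hatcher08}. The induction on weight follows Hatcher--Margalit \cite{hm} and Minahan \cite{minahan}. For ordinary homologous curves, the analogue of Theorem \ref{thm:X} is proved in the recent preprints \cite{pre1,pre2}, which we do not use. Our arguments with arcs adapt those of Hatcher \cite{hatcher91} and of \cite{bfmwz}.

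In Section \ref{sec:gen}, we write $\K_g$ as a quotient of a finitely presented group on which $\M_{g-1,1}$ acts. In Section \ref{sec:cuts}, we estimate the connectivity of some posets of subsurfaces. These serve as descending links in Section \ref{sec:X}, where we prove Theorem \ref{thm:X}. In Section \ref{sec:pres}, we prove Theorem \ref{main}.

\section{The Prym kernel}\label{sec:gen}
In this section, we fix notation and find generators of $\K_g$. See \cite{fm} for the chain relation, the Birman exact sequence and the change of coordinates principle.

\subsection{Definition of the Prym representation}
Put $\Sigma=\Sigma_g$ and $\hat\Sigma=\Sigma_{2g-1}$. Let $t$ be the deck transformation of $p_2$, and $\rho\in H^1(\Sigma;\Z/2\Z)$ its monodromy. A closed curve is \emph{even} or \emph{odd} according to the value of $\rho$ on it. Let $\M_{g,r}(p_2)\subset\M_{g,r}$ be the stabilizer of $\rho$.

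The group $\hat\M:=\hat\M_{(g)}(p_2)$ is the group of components of the centralizer of $t$ in the group of orientation-preserving diffeomorphisms of $\hat\Sigma$. It is an extension of $\M_g(p_2)$ by $\langle t\rangle$. For $r=1$, lifts are required to fix the boundary, so $\hat\M_{(g,1)}(p_2)\cong\M_{g,1}(p_2)$. Capping the boundary gives a surjection $\hat\M_{(g,1)}(p_2)\to\hat\M$ \cite[Lemma 3.4]{sato}.

Half the intersection form is unimodular on
\[
H^-=\{z\in H_1(\hat\Sigma;\Z)\mid t_*z=-z\},
\]
and $\tilde\iota$ is the action on $H^-$. We write $\K=\K_g$. Since $\tilde\iota(t)=-1$, the projection $\hat\M\to\M_g$ is injective on $\K$.

Choose simple closed curves $A,B$ meeting once, with $B$ Poincar\'e dual to $\rho$. Let $\M_B$ be the mapping class group of $\Sigma$ cut along $B$. Let $S\cong\Sigma_{g-1,1}$ be the complement of a neighborhood of $A\cup B$, with mapping class group $\M_S\subset\M_B$ and Torelli group $\I_S$. Capping both boundary components gives $\M_B\to\M_{g-1}$, and we put
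\[
P:=\Ker(\M_B\to\M_{g-1}).
\]
This is the framed pure braid group of two discs in $\Sigma_{g-1}$, so it is finitely presented. Since $\M_S$ surjects onto $\M_{g-1}$, we have $\M_B=P\M_S$.

The cover is trivial over $\Sigma-B$. So each $f\in\M_B$ has a lift $\hat f\in\hat\M$ preserving both sheets. For a curve $C\subset\Sigma-B$, let $\hat C$ be its lift to a fixed sheet. The map $C\mapsto\hat C-t\hat C$ induces a symplectic isomorphism $H_1(\Sigma_{g-1};\Z)\cong H^-$, under which $\tilde\iota(\hat f)$ is the usual action of $f$. Hence $\M_S$ surjects onto $\Sp(2g-2;\Z)$ with kernel $\I_S$, and $\hat P\subset\K$.

Let $\hat a$ be the Dehn twist along the connected curve $p_2^{-1}(A)$. It lifts $T_A^2$. The class of this curve is $t$-invariant, so $\hat a\in\K$.

\subsection{Generators of the Prym kernel}
Suppose that $\gamma',\gamma''$ bound a regular neighborhood of a chain $C_1,\dots,C_k$, where $k\ge3$ is odd. Put $c_i=T_{C_i}$. Expanding the full twist on $k+1$ strands in the chain relation, we get
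\begin{equation}\label{chain}
T_{\gamma'}T_{\gamma''}=(c_1\cdots c_{k-1})^k\prod_{i=1}^kf_ic_k^2f_i^{-1},\qquad f_i\in\langle c_1,\dots,c_{k-1}\rangle .
\end{equation}
The case $k=3$ was used in \cite{sato}. Generating sets like the next one also appear in \cite{zhong2}.

\begin{proposition}\label{prop:gen}
For $h\ge3$ and $r=0,1$, the group $\M_{h,r}(p_2)$ is generated by $T_A^2$ and the stabilizer of the oriented curve $B$.
\end{proposition}
\begin{proof}
Let $G$ be the subgroup they generate. It contains $T_\gamma^2$ for every curve $\gamma$ meeting $B$ once. Suppose that $\gamma'\cup\gamma''$ is the boundary of a subsurface of positive genus, which $B$ crosses in one arc from $\gamma'$ to $\gamma''$. We can choose the chain so that $C_k$ meets $B$ once and the other $C_i$ miss $B$. Then \eqref{chain} gives
\begin{equation}\label{bp}
T_{\gamma'}T_{\gamma''}^{-1}\in G.
\end{equation}

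Let $r=0$. By \cite[Proposition 3.1]{sato}, $G$ and $\M_h(p_2)$ have the same image in $\Sp(2h;\Z)$. So it suffices to show $\I_h\subset G$. Any two oriented curves homologous to $B$ are joined by a sequence in which consecutive curves are disjoint and cobound a subsurface of genus one \cite{putman08,hm}. The neighbors of $B$ in this sense form two orbits under its stabilizer, one for each side of $B$. They are represented by $u(B)$ and $u^{-1}(B)$, where $u$ is an element \eqref{bp} of genus one. Hence the $G$-orbit of $B$ contains all curves homologous to $B$, and $\I_h\subset G$.

Let $r=1$. The kernel of $\M_{h,1}\to\M_h$ is generated by the boundary twist and the pushes of the boundary along simple loops meeting $B$ at most once. Up to boundary twists, such a push either preserves $B$ or has the form \eqref{bp}.
\end{proof}

\begin{proposition}\label{prop:K}
For $g\ge4$, the group $\K$ is generated by $\hat P$ and $\hat a$.
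\end{proposition}
\begin{proof}
Put $K'=\langle\hat P,\hat a\rangle\subset\K$. The group $\hat\M_S$ normalizes $\hat P$ and commutes with $\hat a$. By Proposition \ref{prop:gen} for $r=1$, we have $\hat\M=K'\hat\M_S$. Thus $K'$ is normal and $\K=K'\hat\I_S$. Let $\bar K\subset\M_g(p_2)$ be the image of $K'$. It suffices to show $\I_S\subset\bar K$.

The group $\M_g(p_2)$ is transitive on odd simple closed curves, so $\bar K$ contains the squares of the twists along all of them. Let $W\subset S$ be a one-holed torus, with twists $c_1,c_2$ along two curves meeting once. Put $z=(c_1c_2)^3$, so that $z^2=T_{\partial W}$. Pushing $W$ along an odd simple loop of $\Sigma/W$ gives $u=T_{\gamma'}T_{\gamma''}^{-1}$, with $\gamma',\gamma''$ odd. By \eqref{chain} with $k=3$, we have $u\equiv z$ modulo $\bar K$. Since $u^2=T_{\gamma'}^2T_{\gamma''}^{-2}\in\bar K$, we get $z^2\in\bar K$.

Odd simple loops generate $\pi_1(\Sigma/W)$. Hence the push of $W$ along any even loop lies in $\bar K$. In particular $\bar K$ contains every bounding pair map of genus one in $S$. These generate $\I_S$ by Johnson \cite{johnson79}.
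\end{proof}

\section{The poset of cuts of a region}\label{sec:cuts}
In this section, we prove the connectivity statements needed in Section \ref{sec:X}.

\subsection{Definition of the poset $U(F)$}
A \emph{region} is a compact connected oriented surface $F$, of genus $h$ with $b\ge1$ boundary components, with the following data. It has a double cover $\hat F$ which is trivial over $\partial F$. One lift of each boundary component is called incoming, and the other outgoing. We require each component of $\hat F$ to have boundary of both kinds.

The region is \emph{pinned} if $\hat F$ is connected, and \emph{free} otherwise. A pinned region with $b=1$ is a \emph{leaf}. A free region with $b=2$ is a \emph{tube}. All other regions are \emph{active}.

\begin{definition}
A \emph{cut} of $F$ is an isotopy class of compact subsurfaces $D\subset F$ containing a collar of $\partial F$, such that:
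\begin{enumerate}
\item each component of $D$ meets $\partial F$;
\item the preimage of $D$ is a disjoint union $D_-\sqcup D_+$ of two copies of $D$, where $D_-$ contains the incoming boundary and $D_+$ the outgoing boundary;
\item the closure of each component of $\hat F-(D_-\cup D_+)$ meets both $D_-$ and $D_+$.
\end{enumerate}
The \emph{frontier} of $D$ is $\partial D-\partial F$, and $\wt(D)$ is its number of components. We denote by $U(F)$ the set of cuts with $\wt(D)<b$, ordered by inclusion.
\end{definition}

The collar itself is a cut of weight $b$, which we call trivial. For a leaf or a tube, $U(F)$ is empty.

\begin{proposition}\label{prop:U}
Let $F$ be active. Then $U(F)$ is nonempty. It is connected if $h\ge4$ or $b\ge7$, and simply connected if $h\ge6$ or $b\ge10$.
\end{proposition}

\subsection{The complex of even arcs}
We consider arcs joining two distinct boundary components, up to isotopies which may slide the endpoints. An arc is \emph{even} if one of its lifts joins two incoming components. A system $\mathbf a$ of at most three disjoint even arcs is \emph{admissible} if $F-\mathbf a$ is connected, and is pinned when $F$ is. The admissible systems form a $2$-dimensional simplicial complex $\G(F)$.

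Regard a system as a graph whose vertices are the boundary components. If this graph is a forest, the system is admissible. Two arcs which do not form a forest form a \emph{bigon}.

In the next two lemmas, we also allow $F$ to have \emph{holes}. These are extra boundary components over which the cover is trivial. Arcs do not end on them, and $b$ does not count them.

\begin{lemma}\label{lem:h}
For active $F$, the complex $\G(F)$ is connected if $h\ge4$, and simply connected if $h\ge6$.
\end{lemma}
\begin{proof}
Let $\T(F)$ be the complex of systems of disjoint one-holed tori in $F$. It is a retract of the complex of chains, so it is $\lfloor(h-3)/2\rfloor$-connected by Hatcher--Vogtmann \cite[Section 5]{hv}. For pinned $F$, let $\T^\circ(F)$ consist of the systems with pinned complement. For free $F$, put $\T^\circ(F)=\T(F)$.

\emph{Step 1. The complex $\T^\circ(F)$ is nonempty for $h\ge2$, connected for $h\ge4$, and simply connected for $h\ge6$.}
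Let $F$ be pinned. Call a system $\tau$ bad if the cover is nontrivial on each of its tori and trivial on $F-\tau$. A simplex lies outside $\T^\circ(F)$ exactly when it has a bad face. The join of a proper face of a bad $\tau$ with any simplex of its link lies in $\T^\circ(F)$. This link is $\T(F-\tau)$, and $F-\tau$ has genus $h-\dim\tau-1$. So in the stated ranges we can remove the bad simplices from a path or a disc by filling in their links, as in \cite[Section 2]{hv}.

\emph{Step 2. Let $W$ be a vertex of $\T^\circ(F)$. Any two vertices of $\G(F-W)$ are joined in $\G(F)$, and any edge loop in $\G(F-W)$ is null-homotopic in $\G(F)$.}
Choose a nonseparating curve $C\subset W$ over which the cover is trivial. Cut along $C$, and regard its two sides $C^\pm$ as holes. Choose an even arc $\alpha_0$ of $F$ which crosses $C$ once. This is possible because $F-C$ is pinned when $F$ is. The curve $C$ divides $\alpha_0$ into two halves ending on $C^+$ and $C^-$.

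Take an edge loop in $\G(F-C)$, drawn in general position with consecutive arcs disjoint. Suppose it meets a half of $\alpha_0$, say the one ending on $C^+$. Let $\beta$ be the arc whose crossing is nearest to $C^+$. Push $\beta$ along $\alpha_0$ across $C^+$, to get an even arc $\beta'$ disjoint from $\beta$.

Let $\gamma$ be a neighbor of $\beta$ in the loop. The pair $\{\beta',\gamma\}$ is admissible in $F-C$, since it becomes isotopic to $\{\beta,\gamma\}$ when the holes are capped. The triple $\{\beta,\beta',\gamma\}$ is admissible in $F$, since the strip between $\beta$ and $\beta'$ is joined to the rest of the complement through $C$. So replacing $\beta$ by $\beta'$ is a homotopy in $\G(F)$, and it removes a crossing.

Eventually the loop misses $\alpha_0$. Each of its edges then spans an admissible triple with $\alpha_0$, because cutting along an arc which ends on a hole affects neither connectedness nor pinnedness. Thus the loop is null-homotopic. The same pushes join any vertex to $\alpha_0$.

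\emph{Step 3.}
Every even arc $\alpha$ lies in $\G(F-W)$ for a vertex $W$ of $\T^\circ(F-\alpha)$. Also $\G(F-\tau)$ is nonempty for every simplex $\tau$ of $\T^\circ(F)$. Steps 1 and 2 now show that $\G(F)$ is connected for $h\ge4$.

Let $h\ge6$, and put $Y=\bigcup_\tau\tau\times\G(F-\tau)^{(1)}$, where $\tau$ runs over the $2$-skeleton of $\T^\circ(F)$. The fibers over vertices and edges are connected by the case just proved, and those over triangles are nonempty. So $\pi_1(Y)$ is normally generated by the fibers over vertices. By Step 2, it maps trivially to $\pi_1(\G(F))$. On the other hand, every edge loop of $\G(F)$ lifts to $Y$, because $\T^\circ(F-\mathbf a)$ is nonempty for each edge $\mathbf a$ and connected for each vertex $\mathbf a$.
\end{proof}

\begin{lemma}\label{lem:b}
The complex $\G(F)$ is connected if $b\ge7$, and simply connected if $b\ge10$.
\end{lemma}
\begin{proof}
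Among any three boundary components of a connected surface, some two are joined by an even arc. We use this repeatedly. Say that two even arcs are \emph{matched} if they are disjoint and end on four different components. Pairwise matched arcs form a forest. Fix an even arc $\alpha_0$ ending on components $x,x'$.

If an arc $\beta$ does not end on $x$ or $x'$, we can push it along $\alpha_0$ across $x$, at its crossing nearest to $x$. This gives an even arc $\beta'$ with fewer crossings. The complement of $\beta\cup\beta'$ consists of a strip containing $x$ and one other component $F'$.

Let $b\ge7$. Every arc is matched with an arc $\beta$ which does not end on $x$ or $x'$. The arcs $\beta$ and $\beta'$ are both matched with some arc in $F'$. So we reach an arc matched with $\alpha_0$. Thus the graph of matched arcs is connected. This argument applies to any connected surface on which at least seven components are allowed as ends.

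Let $b\ge10$, and take an edge loop in $\G(F)$. Each edge spans an admissible triple with an arc matched with both of its vertices. We may choose that arc not to end on $x$ or $x'$. After inserting these arcs, consecutive arcs are matched, and no two consecutive arcs end on $x\cup x'$.

Next let $\alpha$ be an arc of the loop which ends on $x\cup x'$. At least seven components differ from $x$, $x'$ and the ends of $\alpha$. So we can replace $\alpha$ by a path of matched arcs in $F-\alpha$ ending on these components.

Finally, remove the crossings with $\alpha_0$ by pushes, always taking the crossing nearest to $x$. The two neighbors of $\beta$ lie in $F'$, and are joined there by a path of arcs matched with both $\beta$ and $\beta'$. Hence each push is a homotopy. The resulting loop lies in the star of $\alpha_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:U}]
For an admissible system $\mathbf a$, let $U_{\mathbf a}\subset U(F)$ consist of the cuts containing $\mathbf a$.
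\begin{itemize}
\item If $\mathbf a$ is a forest, $U_{\mathbf a}$ has a minimum, the regular neighborhood of $\partial F\cup\mathbf a$. In particular $U(F)\ne\emptyset$.
\item If $\mathbf a$ is a bigon, $U_{\mathbf a}\cong U(F-\mathbf a)$. Here $F-\mathbf a$ is active, of genus $h-1$, with $b$ boundary components.
\item In all cases $U_{\mathbf a}\ne\emptyset$. Indeed, a forest of even arcs in $F-\mathbf a$ lowers the weight to $1$ if $F$ is pinned, and to $2$ if $F$ is free.
\end{itemize}

Let $D\in U(F)$. Some component of $D$ contains more components of $\partial F$ than frontier curves. So $D$ contains arcs, and they are all even. We claim that any two are joined by a path of admissible pairs in $D$. This is clear if two components of $D$ contain arcs.

Otherwise all the arcs lie in one component $D_0$. Surger one arc along another, at the crossing nearest to an endpoint of the latter. At least one of the two pieces joins distinct components. Repeating this, we join any two arcs by a sequence of disjoint pairs. Such a pair is admissible unless it is a bigon separating $D_0$. In that case we insert an arc admissible with both. We use an arc from a third component of $\partial F$ if $D_0$ contains one, and a nonseparating arc in a side of positive genus if there is one. If neither exists, $D_0$ is a pair of pants and contains only one arc. This proves the claim.

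It follows that $U(F)$ is connected whenever $\G(F)$ is. Now let $h\ge6$ or $b\ge10$. Then $U_{\mathbf a}$ is connected for every edge $\mathbf a=\{\alpha,\alpha'\}$. Map this edge to the path $\min U_\alpha\le D\ge\min U_{\alpha'}$, where $D\in U_{\mathbf a}$. Its homotopy class does not depend on $D$. The map extends over triangles, since $U_{\mathbf a}\neq\emptyset$ for triples. By the claim, it is surjective on $\pi_1$. Lemmas \ref{lem:h} and \ref{lem:b} finish the proof.
\end{proof}

\subsection{The cores of a leaf}
A \emph{core} of a leaf $Z$ is a subsurface $Z'$ of smaller genus with one boundary component, such that the cover is trivial over $Z-Z'$. Then $Z'$ is a leaf and $Z-Z'$ is a tube. Let $E(Z)$ be the poset of isotopy classes of cores.

\begin{lemma}\label{lem:core}
The poset $E(Z)$ is nonempty if $Z$ has genus $h\ge2$, and connected if $h\ge3$.
\end{lemma}
\begin{proof}
Identify $Z$ with $\Sigma_{h,1}$. A neighborhood $Z_1$ of $A\cup B$ is a core. Every core contains a core of genus one, and $\M_{h,1}(p_2)$ is transitive on these. By Putman's criterion \cite{putman08}, it suffices to find generators of this group which keep $Z_1$ in its component.

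By Proposition \ref{prop:gen} and the Birman exact sequence, the group is generated by elements preserving $Z_1$, together with the pushes of either side of $B$ along the standard loops of the other handles. Each such push is supported in a core of genus two containing $Z_1$.
\end{proof}

\section{The simple connectivity of the complex $X_y$}\label{sec:X}
In this section, we prove Theorem \ref{thm:X}. We embed $X_y$ in a poset of cycles, and extend its covering spaces over that poset by induction on weight.

\subsection{The poset of symmetric multicurves}
Fix a primitive $y\in H^-$. A \emph{multicurve} on $\hat\Sigma$ is a set of disjoint essential oriented curves, no two of which are isotopic as unoriented curves. We consider it up to isotopy. A curve points into the component on its left. Write $\bar c$ for $t(c)$ with the reversed orientation. A multicurve or a cycle is \emph{symmetric} if it is invariant under $c\mapsto\bar c$. A symmetric multicurve contains no $t$-invariant curve, so it projects to a system of disjoint even curves on $\Sigma$.

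The vertices of $X_y$ are the symmetric multicurves $\{c,\bar c\}$ with $[c]=y$, and its simplices are the disjoint collections of them. A vertex projects to a separating curve. For example, let $C\subset S$ be nonseparating and $y=\hat C-t\hat C$. Then a neighborhood of the union of $C$ and an odd curve meeting $C$ once is bounded by a vertex. Every primitive $y$ has this form.

For a symmetric multicurve $M$, let $\Delta(M)$ be the polyhedron of symmetric cycles $k=\sum_{c\in M}k_cc$ with $k_c\ge0$ and $[k]=y$. The \emph{weight} of $k$ is $|k|=\sum k_c$.

\begin{definition}
The poset $\cP$ consists of the symmetric multicurves $M$, ordered by inclusion, such that:
\begin{enumerate}
\item each component of $\hat\Sigma-M$ has a curve pointing into it and a curve pointing out of it;
\item some $k\in\Delta(M)$ has all its coefficients positive.
\end{enumerate}
We put $m(M)=\min_{k\in\Delta(M)}|k|$ and $\cP_w=\{M\in\cP\mid m(M)\le w\}$.
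\end{definition}

Let $M'\in\cP$, and let $M$ be the support of a point of $\Delta(M')$. A closed path which crosses only curves of $M'-M$ has intersection number zero with $y$. So the dual directed graph of $M'$ has no directed cycle made of edges in $M'-M$. We call this fact \emph{acyclicity}. Taking a source and a sink in each component of $\hat\Sigma-M$, we see that $M\in\cP$. Thus the elements below $M'$ correspond to the faces of $\Delta(M')$.

A nonnegative cycle $k$ of class $y$ on a multicurve defines a function from the complementary components to $\R/\Z$, which increases by $k_c$ across $c$. For generic $\theta\in\R/\Z$, the level set at $\theta$ is a nonnegative integral cycle $z_\theta$ of class $y$ on the same multicurve, and
\begin{equation}\label{level}
k=\int_{\R/\Z}z_\theta\,d\theta .
\end{equation}
The cycle $(z_\theta+\bar z_\theta)/2$ is symmetric and has weight $|z_\theta|$. Hence $m(M)$ is a positive integer, and $m(M)=1$ exactly when $M$ contains a curve of class $y$. Keeping only those curves gives an order-preserving retraction of $\cP_1$ onto the poset of simplices of $X_y$.

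A \emph{local system} on a poset is a functor to the category of sets and bijections. This is the same as a covering space of its realization.

\begin{lemma}\label{lem:teich}
Every local system on $\cP$ restricts to a constant local system on $X_y$.
\end{lemma}
\begin{proof}
We follow \cite{bbm}. Let $\xi$ be a point of the Teichm\"uller space of $\Sigma$, and lift the metric to $\hat\Sigma$. Consider the nonnegative integral combinations of oriented closed geodesics of class $y$. Let $\ell$ be their least length, and let $M(\xi)$ be the union of the supports of the finitely many which attain it.

After resolving its crossings, an integral cycle of class $ny$ splits by \eqref{level} into $n$ integral cycles of class $y$. So its length is at least $n\ell$. The inequality is strict if the cycle has a crossing, or contains a nonzero null-homologous subcycle. Apply this to the sum of all the shortest cycles, and to its multiples. We find that $M(\xi)$ is a multicurve satisfying condition 1. It is symmetric, and the average of the shortest cycles gives condition 2. Thus $M(\xi)\in\cP$.

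The length spectrum is discrete, so $M(\xi')\subset M(\xi)$ for $\xi'$ near $\xi$. Hence a local system on $\cP$ pulls back to a local system on Teichm\"uller space, where it is constant.

It remains to follow the edge paths of $X_y$ by paths of metrics. For an edge $\{v,v'\}$, extend the two projected curves to a pants decomposition. Let their lengths run from $(\varepsilon,1)$ through $(\varepsilon,\varepsilon)$ to $(1,\varepsilon)$, with the other Fenchel--Nielsen coordinates fixed. For small $\varepsilon$, the collar lemma shows that $M(\xi)$ runs through $v$, $v\cup v'$, $v'$. At a vertex $v$, join the paths for two adjacent edges by keeping the length of $v$ equal to $\varepsilon$, and moving the other coordinates along a path independent of $\varepsilon$. For small $\varepsilon$, we have $M(\xi)=v$ along it. So the local system has trivial holonomy along every edge loop. Its fibers at any two vertices are in bijection, since Teichm\"uller space is connected.
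\end{proof}

\subsection{The descending links}
For $M\in\cP$, the components of $\Sigma$ cut along $p_2(M)$ are regions in the sense of Section \ref{sec:cuts}. We call them the regions of $M$.

Two points of $\Delta(M)$ differ by the boundary of a real function $f$ on the components of $\hat\Sigma-M$ with $f\circ t=-f$. So $\dim\Delta(M)$ is the number of free regions. Call $M$ \emph{flat} if the weight is constant on $\Delta(M)$. This means that each component of $\hat\Sigma-M$ has as many incoming as outgoing boundary curves. In this case $\Delta(M)$ is compact. For flat $M$, put
\[
L(M)=\{M'\in\cP\mid M'\supset M,\ m(M')<m(M)\}.
\]

\begin{lemma}\label{lem:link}
Let $M$ be flat with $m(M)\ge2$. Then $L(M)$ is nonempty, and is homotopy equivalent to the join of the posets $U(F)$ over the active regions $F$ of $M$. If $M_1\supset M$ is flat and has the same active regions, the inclusion $L(M_1)\subset L(M)$ is a homotopy equivalence.
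\end{lemma}
\begin{proof}
Suppose that $M$ has no active region. Then each component of $\hat\Sigma-M$ has one incoming and one outgoing curve, so all the curves are homologous. As $y$ is primitive, this gives $m(M)=1$. Hence there is an active region, and the join is nonempty.

Realize the join as the poset $J$ of tuples $(D_F)$ in which each $D_F$ lies in $U(F)$ or is trivial, and not all are trivial. To a chain in $J$, associate the union of $M$ with the lifts of all the frontiers, identifying parallel curves. We orient them out of $D_-$ and into $D_+$. The definition of a cut gives condition 1 for this union. Adding a small multiple of $\partial(1_{D_+}-1_{D_-})$ to an interior point of $\Delta(M)$ puts positive coefficients on the frontier of $D$. It changes the weight by a positive multiple of $\wt(D)-b$. So we obtain a poset map $\varphi$ from the chains of $J$ to $L(M)$.

Fix $M'\in L(M)$. Then $\varphi^{-1}(L(M)_{\le M'})$ is the barycentric subdivision of the join of the posets $U(F)_{M'}$, which consist of the cuts in $U(F)$ whose frontier curves lift to curves of $M'$.

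Let $V_F$ be the convex cone of functions $f$ on the components of $\hat F-M'$ which satisfy $f\circ t=-f$ and do not decrease across the curves of $M'-M$. The tangent cone of $\Delta(M')$ at an interior point of $\Delta(M)$ is $\prod_FV_F$. For $f\in V_F$ and $s>0$, the set $\{f<-s\}$, together with a collar of the incoming boundary, is the part $D_-$ of a cut. Here we push it off the outgoing boundary, and acyclicity gives conditions 1 and 3 in the definition of a cut. Every cut with frontier in $M'$ arises in this way.

Decomposing $f$ into its sublevel sets triangulates the space of rays of $V_F$ by the chains of nontrivial such cuts. The derivative of the weight is linear on $V_F$, and is negative exactly at the vertices in $U(F)_{M'}$. Its negative set is convex, and deformation retracts to the full subcomplex on those vertices. So each $U(F)_{M'}$ is empty or contractible. At least one is nonempty, because $m(M')<m(M)$. The join is therefore contractible, and $\varphi$ is a homotopy equivalence by Quillen's fiber lemma \cite{quillen}.

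For the last statement, the maps $\varphi,\varphi_1$ for $M,M_1$ have the same domain and satisfy $\varphi\le\varphi_1$. So they are homotopic in $L(M)$.
\end{proof}

\subsection{Extension of local systems}
\begin{proposition}\label{prop:ext}
Let $g\ge18$ and $w\ge2$. Every local system $\cL$ on $\cP_{w-1}$ extends to $\cP_w$.
\end{proposition}
\begin{proof}
Let $\cF$ be the set of flat $M$ with $m(M)=w$. We call $M\in\cF$ a \emph{$d$-cell} if it has $d$ free regions. Send each $M$ with $m(M)=w$ to the support of the face of $\Delta(M)$ of least weight. Together with the identity on $\cP_{w-1}$, this is an order-preserving retraction $\cP_w\to\cP_{w-1}\cup\cF$. So it suffices to extend $\cL$ over $\cF$.

A \emph{trivialization} on a subposet is a set of sections of $\cL$ over it whose evaluation at each point is bijective. On a connected poset there is at most one. On a simply connected poset there is exactly one. Restriction along a homotopy equivalence is a bijection on trivializations.

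We will construct a trivialization $\theta_v$ on $L(v)$ for each $0$-cell $v$, so that $\theta_v$ and $\theta_{v'}$ agree on $L(e)$ whenever $v,v'$ are the ends of a $1$-cell $e$. This is enough. For $M\in\cF$, the $1$-skeleton of $\Delta(M)$ is connected, so all its vertices induce the same trivialization on $L(M)$. Define $\cL(M)$ to be this set of sections. Evaluation and restriction give the required bijections, since $L(M)$ is always nonempty.

For $M\in\cF$, let $x(M)$ be the sum of $(\text{genus}-1)$ over its leaves. A \emph{shrinking} $d$ of $M$ is a choice of a core in one or more of its leaves. Let $M\cup d$ be obtained by adding the boundaries of these cores. Let $M_d$ be obtained from $M\cup d$ by deleting the boundaries of the corresponding leaves. Both lie in $\cF$, and $x(M_d)<x(M)$. The shrinkings form the join of the posets $E(Z)$, which is connected if $x(M)\ge2$, by Lemma \ref{lem:core}. The multicurves $M$ and $M\cup d$ have the same active regions.

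\emph{Step 1. There are trivializations $\theta_v$ such that $\theta_v$ and $\theta_{v_d}$ agree on $L(v\cup d)$ for every shrinking $d$.}
We use induction on $x(v)$. If $L(v)$ is simply connected, take its unique trivialization. The agreement holds because $L(v\cup d)\simeq L(v)$ is connected.

Otherwise, Lemma \ref{lem:link} and Proposition \ref{prop:U} leave two possibilities. There is one active region, with $h\le5$ and $b\le9$, or there are two, each with $h\le3$ and $b\le6$. All other regions are leaves. Counting genus, we get $g\le14+x(v)$ in the first case and $g\le16+x(v)$ in the second. Hence $x(v)\ge2$.

Choose a shrinking $d$. Let $\theta_v$ be the unique trivialization which agrees with $\theta_{v_d}$ on $L(v\cup d)$. Suppose that $d'$ shrinks further than $d$. By induction, $\theta_{v_d}$ and $\theta_{v_{d'}}$ agree on $L(v_d\cup d')$. This contains $L(v\cup d\cup d')$, whose inclusion in $L(v)$ is a homotopy equivalence. So $d$ and $d'$ give the same $\theta_v$. Since the poset of shrinkings is connected, $\theta_v$ does not depend on $d$.

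\emph{Step 2. If $e$ is a $1$-cell with ends $v,v'$, then $\theta_v$ and $\theta_{v'}$ agree on $L(e)$.}
The cell $e$ has one free region, which is a tube or is active. We use induction on the sum of $x(e)$ and the genus of the tube, if there is one. We may assume that $L(e)$ is disconnected. Then $e$ has exactly one active region, with $h\le3$ and $b\le6$.

If $e$ has a tube adjacent to a leaf, then $e=v\cup d$ and $v'=v_d$ after possibly exchanging $v$ and $v'$. This case is Step 1.

Suppose that $e$ has a tube of genus at least two which is not adjacent to a leaf. Divide it by a curve into two tubes of positive genus. This gives a $2$-cell $M$ for which $\Delta(M)$ is a triangle with $e$ as one side. The other two sides have tubes of smaller genus and the same leaves. By induction, $\theta_v$ and $\theta_{v'}$ agree on $L(M)$. They agree on $L(e)$ because $L(M)\subset L(e)$ is a homotopy equivalence.

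In the remaining cases there is no tube, or there is a tube of genus one with both ends on the active region. Then $g\le10+x(e)$, so some leaf $Z$ has a core $d$. The statement holds for the $1$-cell $e_d$ by induction. The end of $e_d$ corresponding to $v$ is $v_d$ if $v$ contains the boundary of $Z$, and is $v$ otherwise. The same holds for $v'$. By Step 1, $\theta_v$ and $\theta_{v'}$ agree on $L(e\cup d)$, and hence on $L(e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:X}]
Take the covering space of $X_y$ which is the universal cover over one component and empty over the others. It extends to $\cP_1$ by the retraction, and then to $\cP=\bigcup_w\cP_w$ by Proposition \ref{prop:ext}. By Lemma \ref{lem:teich} it is constant. Hence $X_y$ is connected and simply connected.
\end{proof}

\section{A finite presentation of the Prym kernel}\label{sec:pres}
In this section, we assume $g\ge18$ and prove Theorem \ref{main}. Put
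\[
\Pi=P*\langle\hat a\rangle .
\]
This group is finitely presented. The group $\M_S$ acts on it, by conjugation on $P$ and trivially on $\hat a$. By Proposition \ref{prop:K}, there is an $\M_S$-equivariant surjection $\Pi\to\K$. Let $R$ be its kernel. Write $R$ as the union of subgroups $R_1\subset R_2\subset\cdots$, each of which is the normal closure in $\Pi$ of a finite set.

\subsection{The action of a Dehn twist on the relations}
The group $\K$ acts on $X_y$. For a vertex $v=\{c,\bar c\}$, put $T_v=T_cT_{\bar c}\in\hat\M$. It acts on $H^-$ by $z\mapsto z+2(z\cdot y)y$, with a suitable sign convention, and this does not depend on $v$. So $d_{vw}:=T_wT_v^{-1}$ lies in $\K$. We have $nT_vn^{-1}=T_{nv}$ for $n\in\K$. The elements $T_v$ for the vertices of a simplex commute and fix all those vertices.

\begin{lemma}\label{lem:limit}
Fix a vertex $v_0$. The group $\K$ is a direct limit of finitely presented groups $N_i$ with compatible automorphisms $\tau_i$, which induce conjugation by $T_{v_0}$ on $\K$.
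\end{lemma}
\begin{proof}
Define a groupoid whose objects are the vertices of $X_y$. Its generators are arrows $[n]_v:v\to nv$ for $n\in\K$, and arrows $e_{vw}:v\to w$ for adjacent $v,w$. With the convention $e_{vv}=1$, the relations are
\begin{enumerate}
\item $[n']_{nv}[n]_v=[n'n]_v$,
\item $[n]_we_{vw}=e_{nv,nw}[n]_v$,
\item $e_{wu}e_{vw}=e_{vu}$, when $u,v,w$ lie in one simplex.
\end{enumerate}
This is the semidirect product of the edge path groupoid with $\K$. Label $[n]_v$ by $n$ and $e_{vw}$ by $1$. By Theorem \ref{thm:X}, the labels identify the group of loops at $v_0$ with $\K$.

Define mutually inverse substitutions $\tau^{\pm1}$ on the generators by
\[
[n]_v\mapsto[n]_v,\qquad e_{vw}\mapsto[d_{vw}]_w^{\pm1}e_{vw}.
\]
They fix the relations of type 1. The images of a relation of type 2 follow from that relation and finitely many of type 1, since $nd_{vw}=d_{nv,nw}n$. The images of a relation of type 3 follow from that relation, the relation $[d_{vw}]_ue_{wu}=e_{wu}[d_{vw}]_w$ of type 2, and finitely many of type 1. Here we use $d_{wu}d_{vw}=d_{vw}d_{wu}=d_{vu}$.

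The additional relations involve no new objects or edges, and their types strictly decrease. So every finite set of generators and relations lies in a finite one which presents a connected groupoid containing $v_0$, on which $\tau$ is an automorphism. Let the $N_i$ be the groups of loops at $v_0$ in an increasing exhaustion by such presentations. Their direct limit is $\K$. Finally, $\tau$ sends an arrow $v\to w$ with label $n$ to one with label $T_wnT_v^{-1}$, as one checks on generators.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $T\in\M_S$ be the Dehn twist along a nonseparating curve. For every $j$ there is $j'$ such that $T^n(R_j)\subset R_{j'}$ for all $n\in\Z$.
\end{lemma}
\begin{proof}
Let $C$ be the curve, and take $y=\hat C-t\hat C$. The lift $\hat T$ acts on $H^-$ by $z\mapsto z+\frac12(z\cdot y)y$. Hence $\hat T^4T_{v_0}^{-1}\in\K$. So there is an automorphism $\psi$ of $\Pi$ which differs from $T^4$ by an inner automorphism and induces conjugation by $T_{v_0}$ on $\K$. Since $R_j$ is normal, $\psi^n(R_j)=T^{4n}(R_j)$.

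The group $\Pi/R_j$ is finitely presented. So for large $i$, the map $\Pi\to\K$ factors through a homomorphism $\lambda:\Pi\to N_i$ which kills $R_j$. The identity $\lambda\psi=\tau_i\lambda$ holds in the limit, and can be checked on finitely many generators. We may therefore assume that it holds in $N_i$. Then $\psi^n(R_j)\subset\Ker\lambda$ for all $n\in\Z$.

The group $N_i$ is also finitely presented. So for large $j''$, the map $N_i\to\K$ lifts to $\Pi/R_{j''}$, in such a way that its composite with $\lambda$ is the quotient map. Thus $\Ker\lambda\subset R_{j''}$. Choose $j'$ so that $R_{j'}$ contains $T^s(R_{j''})$ for $s=0,1,2,3$.
\end{proof}

\subsection{Proof of the main theorem}
We use two known theorems. For the form of the first one stated here, see \cite{gaifullin1}.

\begin{theorem}[Tavgen \cite{tavgen}]\label{tavgen}
For $n\ge2$, there are transvections $t_1,\dots,t_m$ along primitive vectors such that $\Sp(2n;\Z)=\langle t_1\rangle\cdots\langle t_m\rangle$.
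\end{theorem}

\begin{theorem}[Bridson--Howie--Miller--Short \cite{bhms}]\label{123}
Let $G_1\to Q$ and $G_2\to Q$ be surjections from finitely presented groups. If $Q$ is of type $F_3$ and the first kernel is finitely generated, then the fiber product $G_1\times_QG_2$ is finitely presented.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=0$. The groups $\hat\M$ and $\M_S$ are finitely presented, and $Q=\Sp(2g-2;\Z)$ is of type $F_3$ \cite{bs}. The kernel $\K$ is finitely generated by Proposition \ref{prop:K}. The map $(n,f)\mapsto(n\hat f,f)$ identifies $\K\rtimes\M_S$ with $\hat\M\times_Q\M_S$, which is finitely presented by Theorem \ref{123}. So the kernel $R$ of $\Pi\rtimes\M_S\to\K\rtimes\M_S$ is the normal closure of a finite set. Hence, for some $j$,
\begin{equation}\label{orbit}
R=\langle f(R_j)\mid f\in\M_S\rangle .
\end{equation}

The group $\I_S$ is finitely generated \cite{johnson83}, and it acts on $\K$ by inner automorphisms. For all large $j'$, each of its generators and their inverses therefore agrees modulo $R_{j'}$ with an inner automorphism of $\Pi$. So $R_{j'}$ is $\I_S$-invariant for all large $j'$.

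By Theorem \ref{tavgen}, there are twists $T_1,\dots,T_m$ along nonseparating curves in $S$ such that every $f\in\M_S$ can be written as
\[
f=f_0T_1^{n_1}\cdots T_m^{n_m},\qquad f_0\in\I_S,\quad n_i\in\Z .
\]
Apply Lemma \ref{lem:twist} to $T_m,\dots,T_1$ in turn. We obtain a single $j'$ such that $f(R_j)\subset R_{j'}$ for all $f\in\M_S$. By \eqref{orbit}, $R=R_{j'}$. Thus $\K=\Pi/R_{j'}$ is finitely presented.

Let $r=1$. The group $\K_{g,1}$ is an extension of $\K$ by the kernel of $\hat\M_{(g,1)}(p_2)\to\hat\M$. This kernel has index two in the fundamental group of the unit tangent bundle of $\Sigma$, so it is finitely presented. Hence $\K_{g,1}$ is finitely presented as well.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bbm} M. Bestvina, K.-U. Bux and D. Margalit, \emph{The dimension of the Torelli group}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem{birman} J. S. Birman, \emph{Braids, links, and mapping class groups}, Ann. of Math. Studies 82, 1974.
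\bibitem{bh} J. S. Birman and H. M. Hilden, \emph{On isotopies of homeomorphisms of Riemann surfaces}, Ann. of Math. \textbf{97} (1973).
\bibitem{bs} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973).
\bibitem{bhms} M. R. Bridson, J. Howie, C. F. Miller III and H. Short, \emph{On the finite presentation of subdirect products and the nature of residually free groups}, Amer. J. Math. \textbf{135} (2013).
\bibitem{bfmwz} K.-U. Bux, M. Fluch, M. Marschler, S. Witzel and M. Zaremsky, \emph{The braided Thompson's groups are of type $F_\infty$}, J. Reine Angew. Math. \textbf{718} (2016).
\bibitem{ershov} M. Ershov, \emph{On finite presentability of some partial Torelli subgroups of $\mathrm{Aut}(F_n)$}, arXiv:2601.01377.
\bibitem{fm} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.
\bibitem{gaifullin1} A. A. Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.
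\bibitem{gaifullin2} A. A. Gaifullin, \emph{Finite generation of the second homology group of the genus three Torelli group}, arXiv:2611.20353.
\bibitem{hatcher91} A. Hatcher, \emph{On triangulations of surfaces}, Topology Appl. \textbf{40} (1991).
\bibitem{hatcher08} A. Hatcher, \emph{The cyclic cycle complex of a surface}, arXiv:0806.0326.
\bibitem{hm} A. Hatcher and D. Margalit, \emph{Generating the Torelli group}, Enseign. Math. \textbf{58} (2012).
\bibitem{hv} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. \textbf{17} (2017).
\bibitem{johnson79} D. Johnson, \emph{Homeomorphisms of a surface which act trivially on homology}, Proc. Amer. Math. Soc. \textbf{75} (1979).
\bibitem{johnson83} D. Johnson, \emph{The structure of the Torelli group I}, Ann. of Math. \textbf{118} (1983).
\bibitem{kp} M. Kassabov and A. Putman, \emph{Equivariant group presentations and the second homology group of the Torelli group}, Math. Ann. \textbf{376} (2020).
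\bibitem{looijenga} E. Looijenga, \emph{Prym representations of mapping class groups}, Geom. Dedicata \textbf{64} (1997).
\bibitem{minahan} D. Minahan, \emph{The acyclicity of the complex of homologous curves}, arXiv:2305.12548.
\bibitem{mp} D. Minahan and A. Putman, \emph{The second rational homology of the Torelli group}, preprint.
\bibitem{putman08} A. Putman, \emph{A note on the connectivity of certain complexes associated to surfaces}, Enseign. Math. \textbf{54} (2008).
\bibitem{quillen} D. Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. \textbf{28} (1978).
\bibitem{sato} M. Sato, \emph{The abelianization of a symmetric mapping class group}, arXiv:0705.2078.
\bibitem{tavgen} O. I. Tavgen, \emph{Bounded generation of Chevalley groups over rings of algebraic $S$-integers}, Math. USSR-Izv. \textbf{36} (1991).
\bibitem{zhong1} X. Zhong, \emph{Abelianization of symmetric mapping class groups}, arXiv:2607.24271.
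\bibitem{zhong2} X. Zhong, \emph{Rigidity of the period map up to finite covers}, arXiv:2608.29351.
\bibitem{pre1} \emph{The complex of homologous curves is 1-connected}, preprint, arXiv:2612.45493.
\bibitem{pre2} \emph{On a theorem by Minahan}, preprint, arXiv:2612.43818.
\end{thebibliography}
\end{document}
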